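\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\rd}[1]{\R^{#1}}
\newcommand{\bbx}{\hfill\rule{.46em}{.46em}}
\newcommand{\inter}{\mathop{\rm int}}
\newcommand{\conv}{{\rm conv}}
\newcommand{\pf}[1]{\vskip 1mm\noindent{\bf #1. }}
\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}

\begin{document}
\title{Hadwiger's covering problem and volumes of polar convex bodies
\footnotetext{2020 Mathematics Subject Classification 52C17, 52A40.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every convex body in $\rd{d}$, $d\geq 3$, is covered by
at most $2^d(d\log d+d\log\log d+5d)$ translates of its interior. This
removes the symmetry assumption from a classical estimate of Rogers,
and gives Hadwiger's conjectured bound $2^d$ up to a factor of order
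$d\log d$. The fractional form of the conjecture is proved in full,
with parallelepipeds as the only extremal bodies.

For centrally symmetric bodies we use the reverse Santal\'o inequality
to lower the bound to $Cd\,2^d$. We also show that simplices minimize
the additive energy among convex bodies of given volume. Hence every
convex body has a centrally symmetric subset of relative volume at
least $(16/27)^d$.
\end{abstract}

\section{Introduction and notations}

Let $K$ be a {\em convex body\/} in $\rd{d}$, that is, a compact convex
set whose interior $\inter K$ is not empty. For $z\in\inter K$ let
\[K^{*z}=\{u\in\rd{d}\,;\,\langle u,x-z\rangle\leq 1
\mbox{ for all }x\in K\}\]
be its {\em polar body\/} about $z$. Volume is denoted by $|\cdot|$. We
write $K^*$ for the polar body of least volume; if $K=-K$, this is
$K^{*0}$.

Several extremal problems on polar bodies change their nature when
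central symmetry is dropped. Meyer and Reisner \cite{M-R} removed the
symmetry assumption from a convexity theorem of Campi and Gronchi
\cite{C-G}, and applied the result to Mahler's problem on the minimum
of $|K||K^*|$. Solutions of that problem have since appeared in
preprints, in dimension three \cite{CLXX} and in all dimensions
\cite{OAI}. We consider here another problem, which concerns the faces
of the polar body, and in which the lack of symmetry has been costing
an exponential factor. Our proofs do not depend on the works just
quoted.

Let $H(K)$ be the least number of translates of $\inter K$ that cover
$K$. It is also the least number of smaller positive homothets of $K$
that cover $K$, and the least number of directions that illuminate
$\partial K$. In polar terms, $H(K)$ is the least number of open
half-spaces, bounded by hyperplanes through $0$, such that each proper
face of $K^*$ lies in one of them. See the survey \cite{B-K} for these
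equivalences and for the history. {\em Hadwiger's conjecture\/}
\cite{Had} asserts that
\begin{equation}\label{eq-A}
H(K)\leq 2^d\,,
\end{equation}
with equality only for parallelepipeds. The case $d=2$ is due to Levi
\cite{Levi}. In high dimensions the basic estimate comes from the
covering theorem of Rogers (\cite{Rog}, see \cite{R-Z}):
\begin{equation}\label{eq-B}
H(K)\leq \frac{|K-K|}{|K|}\,(d\log d+d\log\log d+5d)\,.
\end{equation}
The ratio $|K-K|/|K|$ is $2^d$ for centrally symmetric bodies. In
general one only has the inequality of Rogers and Shephard \cite{R-S},
\begin{equation}\label{eq-C}
|K-K|\leq \binom{2d}{d}|K|\,,
\end{equation}
in which equality holds exactly for simplices. So (\ref{eq-B}) gives
$H(K)\leq 4^{d+o(d)}$. Huang, Slomka, Tkocz and Vritsiou \cite{HSTV}
gained a factor $e^{-c\sqrt d}$. The work of Campos, van Hintum, Morris
and Tiba \cite{CHMT}, combined with the solution of the slicing problem
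by Klartag and Lehec \cite{K-L}, gives $H(K)\leq (4-c)^d$ for large
$d$, where $c>0$ is a small absolute constant. This is the best general
bound known to us.

In Section~2 we show (Theorem~\ref{th-A}) that the ratio in
(\ref{eq-B}) can be replaced by $2^d$ for {\em every\/} convex body.
Consequently
\[\max_{K\subset\rd{d}}H(K)=2^{d+o(d)}\,.\]
In the same section we settle the fractional form of (\ref{eq-A}),
including its case of equality (Theorem~\ref{th-B}). This form was
conjectured by Nasz\'odi \cite{Nas}, who proved the inequality for
symmetric bodies. Artstein-Avidan and Slomka \cite{A-S} found the
extremal symmetric bodies.

In Section~3 we turn to symmetric bodies and remove the factor $\log d$
from (\ref{eq-B}). The main step is to count the boundary points that
are hard to cover. We do this in the polar body, by means of the
Blaschke-Santal\'o inequality and its reverse. The exact bound
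(\ref{eq-A}) is not proved in this paper.

In the last section we prove an exact affine inequality in which, as in
Mahler's problem, the minimal bodies are the simplices. It yields an
exponential improvement of the classical lower bound $2^{-d}$ for the
K\"ovner-Besicovitch measure of symmetry.

We write ${\bf 1}_A$ for the indicator function of a set $A$, and
$A+B$ for the Minkowski sum. Logarithms are natural, and measures are
Borel measures. The standard facts on convex bodies that we use,
including the Brunn-Minkowski inequality, can be found in \cite{Sch}.

\section{Covering $K$ by translates of $\inter K$}

\begin{theo}\label{th-A}
Let $K$ be a convex body in $\rd{d}$, $d\geq 3$. Then
\[H(K)\leq 2^d\,(d\log d+d\log\log d+5d)\,.\]
\end{theo}

The following lemma, with $A-T$ in place of $A+T$, is an immediate
consequence of Fubini's theorem. That version is the origin of the
difference body in (\ref{eq-B}). The sign can be changed by passing to
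second moments. This device is known for finite sets in sum-product
theory, where it gives the covering lemma of Shen (\cite{Shen}, see
also \cite{Rud}). The reflection used in the proof also underlies the
bound of Danzer and Gr\"unbaum \cite{D-G} on antipodal sets.

\begin{lem}\label{lem-A}
Let $A\subset\rd{d}$ be compact, let $\nu$ be a probability measure on
$A$, and let $T$ be a convex body. Define
\[F(a)=\nu(a+\inter T)\,,\qquad G(z)=\nu(z-\inter T)\,.\]
Then $\int F=\int G=|T|$ and
\begin{equation}\label{eq-D}
\int_{\rd{d}}F^2=\int_{\rd{d}}G^2\geq\frac{|T|^2}{|A+T|}\,.
\end{equation}
In particular, there is $a\in\rd{d}$ such that
$\nu(a+\inter T)\geq |T|/|A+T|$.
\end{lem}

\pf{Proof}
We have $F=\int{\bf 1}_{y-\inter T}\,d\nu(y)$ and
$G=\int{\bf 1}_{y+\inter T}\,d\nu(y)$. By Fubini's theorem both
functions have integral $|T|$, and
\begin{align*}
\int F^2&=\iint|(y-T)\cap(y'-T)|\,d\nu(y)\,d\nu(y')\,,\\
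\int G^2&=\iint|(y+T)\cap(y'+T)|\,d\nu(y)\,d\nu(y')\,.
\end{align*}
The reflection $x\mapsto y+y'-x$ maps $y-T$ onto $y'+T$, and $y'-T$
onto $y+T$. So the two integrands are equal. Since $G$ vanishes outside
$A+T$, the Cauchy-Schwarz inequality completes the proof of
(\ref{eq-D}).

Put $\theta=|T|/|A+T|$. Then (\ref{eq-D}) says that
$\int F(F-\theta)\geq 0$. As $F\geq 0$ and $\int F>0$, we cannot have
$F<\theta$ everywhere. \bbx
\medskip

We shall also need the following classical fact (see \cite{Stein}).

\begin{lem}\label{lem-B}
Every convex body $K\subset\rd{d}$ contains a centrally symmetric
convex body of volume at least $2^{-d}|K|$.
\end{lem}

\pf{Proof}
The set $K\cap(z-K)$ is symmetric about $z/2$. Its volume, as a
function of $z$, vanishes outside $2K$ and has integral $|K|^2$. \bbx

\pf{Proof of Theorem~\ref{th-A}}
By Lemma~\ref{lem-B} we may assume, after a translation, that $K$
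contains a convex body $S=-S$ with $|S|\geq 2^{-d}|K|$. Let
\[\varepsilon=\frac{1}{d\log d}\,,\qquad
\eta=\frac{\varepsilon}{1+\varepsilon}\,,\qquad
A=(1+\eta)K\,,\qquad T=(1-\eta)K\,.\]
By convexity $A+T=2K$, so that
\[\theta:=\frac{|T|}{|A+T|}=2^{-d}(1+\varepsilon)^{-d}\,.\]

We choose translates greedily, as in \cite{Lov}. Let $U_0=A$. If
$|U_{j-1}|>0$, we apply Lemma~\ref{lem-A} to the normalized Lebesgue
measure on $U_{j-1}$. This gives $a_j\in\rd{d}$ such that the set
$U_j=U_{j-1}\setminus(a_j+\inter T)$ satisfies
$|U_j|\leq(1-\theta)|U_{j-1}|$. If $|U_{j-1}|=0$, any $a_j$ has this
property. Thus $|U_N|\leq e^{-\theta N}|A|$ for all $N$. Since
\[\frac{|A|}{|\eta S|}\leq\left(\frac{2(1+\eta)}{\eta}\right)^d
=(4+2d\log d)^d\,,\]
we get $|U_N|<|\eta S|$ for
\[N=1+\left\lfloor 2^d(1+\varepsilon)^d\,d\,\log(4+2d\log d)
\right\rfloor\,.\]

Let $y\in K$. The set $y+\eta S$ is contained in $A$, and its volume
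is larger than that of $U_N$. So it meets $a_j+\inter T$ for some
$j\leq N$. As $S=-S\subset K$,
\[y\in a_j+(1-\eta)\inter K+\eta S\subset a_j+\inter K\,.\]
Hence $H(K)\leq N$.

It remains to estimate $N$. Put $L=\log d>1$. For $d\geq 3$ we have
$4+2dL\leq 3.22\,dL$, and $\log 3.22<1.17$. Also
$(1+\varepsilon)^d\leq e^{1/L}\leq 1+1.72/L$. Finally,
$\log L\leq L-1$ gives $L+\log L+1.17\leq 2.17\,L$. Therefore
\[\frac{N}{2^dd}\leq\frac{1}{24}+L+\log L+1.17+1.72\cdot 2.17
<L+\log L+5\,.\]
This proves the theorem. \bbx

\subsection{Fractional coverings and the case of equality}

Let $H^*(K)$ be the infimum of $\sum_i w_i$ over all finite families of
weights $w_i\geq 0$ and points $a_i\in\rd{d}$ such that
\[\sum_i w_i{\bf 1}_{a_i+\inter K}\geq 1\quad\mbox{on }K\,.\]
If $y\in\partial K$ lies in $a_i+\inter K$, then the direction $-a_i$
illuminates $y$. So $H^*(K)$ bounds from above the fractional
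illumination number of \cite{Nas}. By compactness, such a weighted
covering remains one when $\inter K$ is replaced by a slightly smaller
homothet of $K$. Thus the next theorem proves the conjectures of both
\cite{Nas} and \cite{A-S}.

\begin{theo}\label{th-B}
For every convex body $K$ in $\rd{d}$ we have $H^*(K)\leq 2^d$, with
equality if and only if $K$ is a parallelepiped.
\end{theo}

\pf{Proof}
For a probability measure $\nu$ on $K$ let
$p(\nu)=\sup_a\nu(a+\inter K)$. The function $p$ is lower
semicontinuous in the weak topology, so it attains a minimum $\theta$.
Lemma~\ref{lem-A}, with $A=T=K$, gives $\theta\geq 2^{-d}$.

Let $\Phi$ be the set of continuous functions $\phi$ on $K$ such that
$0\leq\phi\leq{\bf 1}_{a+\inter K}$ for some $a$, and let
$0<\theta'<\theta$. Suppose that no finite convex combination of
members of $\Phi$ lies in the open convex set
$\{f\in C(K)\,;\,f>\theta'\}$. The Hahn-Banach theorem then gives a
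probability measure $\nu$ with $\int\phi\,d\nu\leq\theta'$ for all
$\phi\in\Phi$. This means that $p(\nu)\leq\theta'$, which is
impossible. So such a combination exists, and $H^*(K)\leq 1/\theta'$.
We conclude that
\[H^*(K)\leq 1/\theta\leq 2^d\,.\]

If $K$ is a parallelepiped, a translate of $\inter K$ contains at most
one of its vertices, and so $H^*(K)=2^d$.

Assume conversely that $H^*(K)=2^d$. Then $p(\nu)=2^{-d}$ for some
$\nu$. The functions of Lemma~\ref{lem-A} satisfy
$\int G^2=\int F^2\leq 2^{-d}|K|$, and therefore
\[\int_{2K}(G-2^{-d})^2=\int G^2-2^{-d}|K|\leq 0\,.\]
That is,
\begin{equation}\label{eq-E}
\nu(z-\inter K)=2^{-d}\quad\mbox{for almost every }z\in 2K\,.
\end{equation}

Let $v$ be an exposed point of $K$, and let $\ell$ be a linear
functional whose maximum on $K$ is attained only at $v$. For $t>0$ we
can find $z\in 2K$ that satisfies the equality in (\ref{eq-E}) and
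$\ell(z)>2\ell(v)-t$. On $z-K$ we then have $\ell>\ell(v)-t$. Hence
$\nu(\{\ell>\ell(v)-t\})\geq 2^{-d}$. Letting $t\to 0$, and recalling
that $p(\nu)=2^{-d}$, we get $\nu(\{v\})=2^{-d}$. So $K$ has finitely
many exposed points. By Straszewicz's theorem it is a polytope, and
each of its vertices has mass $2^{-d}$.

Suppose that a point $y$ of the support of $\nu$ is not a vertex. Write
$y=(1-s)v+sx$, where $v$ is a vertex, $x\in K$ and $0<s<1$. Take
$c\in\inter K$ and $a=(1-s)(v-c)$. Both points
\[v-a=sv+(1-s)c\,,\qquad y-a=sx+(1-s)c\]
lie in $\inter K$. So $a+\inter K$ contains $v$ and a neighborhood of
$y$, and its mass exceeds $2^{-d}$. This is a contradiction.

It follows that $K$ has exactly $2^d$ vertices and that $\nu$ is
uniform on them. By (\ref{eq-E}), $v+K$ and $v'+K$ have disjoint
interiors for distinct vertices $v,v'$. A linear functional
$\ell\neq 0$ that separates these two bodies satisfies
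$|\ell(v)-\ell(v')|\geq\max_K\ell-\min_K\ell$. So any two vertices of
$K$ lie in distinct parallel supporting hyperplanes: the vertices form
an {\em antipodal set}. By the theorem of Danzer and Gr\"unbaum
\cite{D-G}, an antipodal set of $2^d$ points in $\rd{d}$ is the vertex
set of a parallelepiped. \bbx

\section{Reverse Santal\'o inequality and the covering of symmetric
bodies}

For centrally symmetric bodies, Theorem~\ref{th-A} coincides with
(\ref{eq-B}). In this section we improve the order of that bound.

\begin{theo}\label{th-C}
There is an absolute constant $C$ such that every centrally symmetric
convex body $K$ in $\rd{d}$ satisfies
\[H(K)\leq C\,d\,2^d\,.\]
\end{theo}

The dimensions $d\leq 3$ affect only the constant. So we assume that
$d\geq 4$ and $K=-K$, and we denote by $\|\cdot\|$ the norm whose unit
ball is $K$. The Blaschke-Santal\'o inequality \cite{Sant} and the
reverse inequality of Bourgain and Milman \cite{B-M} give an absolute
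constant $\beta\geq 1$ such that
\begin{equation}\label{eq-F}
|L||L^*|\leq\beta^d\,|M||M^*|
\end{equation}
for any two origin symmetric convex bodies $L,M\subset\rd{d}$.

For $y\in\partial K$ and $0\leq s<1$ let
\[M_s(y)=(K-sy)\cap(K+sy)\,.\]
This is the Macbeath region of $K$ at $sy$, moved to the origin. It is
an origin symmetric convex body and it contains $(1-s)K$. So we can
define $\tau(y)\geq 1$ by
\[|M_{1/2}(y)|=2^{-d}\left(1+\frac{\tau(y)-1}{d}\right)^d|K|\,.\]
For example, $\tau=1$ at the vertices of a cube. By the Brunn-Minkowski
inequality, $m(s)=(|M_s(y)|/|K|)^{1/d}$ is concave. As $m(0)=1$, for
$s\geq 1/2$ we have
\[m(s)\leq 1+2s\big(m(1/2)-1\big)=1-s+s\,\frac{\tau(y)-1}{d}\,.\]
This estimate and Bernoulli's inequality give, respectively,
\begin{equation}\label{eq-G}
|M_{1-1/d}(y)|\leq\left(\frac{\tau(y)}{d}\right)^d|K|
\qquad\mbox{and}\qquad
|M_{1/2}(y)|\geq 2^{-d}\,\tau(y)\,|K|\,.
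\end{equation}

The second inequality will show that points with large $\tau$ are easy
to cover. We use the first one to show that there are few points with
small $\tau$. The idea of counting small Macbeath regions by means of
large caps of the polar body is taken from the work of Arya, da Fonseca
and Mount \cite{AFM}. We give direct proofs of the statements that we
need.

\begin{lem}\label{lem-C}
Let $y\in\partial K$, $\tau(y)\leq t$ and $\rho=32\beta t$. Then the cap
\[Q=\{u\in K^*\,;\,\langle u,y\rangle\geq 1-\rho/d\}\]
satisfies $|Q|\geq\rho^{-d}|K^*|$.
\end{lem}

\pf{Proof}
Let $s=1-1/d$ and $P=K^{*sy}$. Since $0\in P$,
\[M_s(y)^*=\conv(P\cup -P)\subset P-P\,.\]
So, by (\ref{eq-C}), (\ref{eq-F}) and (\ref{eq-G}),
\[|P|\geq 4^{-d}|M_s(y)^*|\geq(4\beta)^{-d}\,\frac{|K||K^*|}{|M_s(y)|}
\geq\left(\frac{d}{4\beta t}\right)^d|K^*|\,.\]
On the other hand, $P$ is the image of $K^*$ under the map
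$u\mapsto u/(1-s\langle u,y\rangle)$. Computing the Jacobian, we get
\[|P|=\int_{K^*}\big(1-s\langle u,y\rangle\big)^{-d-1}\,du\,.\]
Now $1-s\langle u,y\rangle$ is at least $1/d$ on $K^*$, and at least
$\rho/(2d)$ on $K^*\setminus Q$. Hence
\[|P|\leq d^{d+1}\left(|Q|+(2/\rho)^{d+1}|K^*|\right)\,.\]
Comparing the two estimates, and using $d\leq 2^d$, we obtain
\[\frac{|Q|}{|K^*|}\geq(8\beta t)^{-d}-(16\beta t)^{-d-1}
\geq\rho^{-d}\,,\]
as required. \bbx

\begin{lem}\label{lem-D}
Let $y_1,\ldots,y_N\in\partial K$ satisfy $\tau(y_i)\leq t$ for all
$i$, and $\|y_i-y_j\|\geq 1/d$ for $i\neq j$. Then
$N\leq(32\beta t)^{5d}$.
\end{lem}

\pf{Proof}
Let $\rho=32\beta t$ and let $Q_i$ be the cap associated with $y_i$ in
Lemma~\ref{lem-C}. By Lemma~\ref{lem-B} there are points $c_i$ and
origin symmetric convex bodies $W_i$ such that
\[c_i+2W_i\subset Q_i\,,\qquad
|W_i|\geq 4^{-d}|Q_i|\geq(4\rho)^{-d}|K^*|\,.\]
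All the sets $c_i+W_i$ lie in $K^*$. So there is a point $w$ for which
the set $I=\{i\,;\,w\in c_i+W_i\}$ has at least $(4\rho)^{-d}N$
elements. Fix $i\in I$ and put $W=W_i$. Then
\[w+W\subset c_i+2W\subset K^*\,.\]
By symmetry and convexity also $W\subset K^*$, that is, $K\subset W^*$.

Let $j\in I$. Since $w\in Q_j$, for every $v\in W$ we have
\[\langle v,y_j\rangle\leq 1-\langle w,y_j\rangle\leq\rho/d\,.\]
Thus $y_j\in\frac{\rho}{d}W^*$. The bodies $y_j+\frac{1}{2d}K$,
$j\in I$, have disjoint interiors, and they lie in
$\frac{2\rho+1}{2d}W^*$. Comparing volumes and using (\ref{eq-F}), we
get
\[\#I\leq(3\rho)^d\,\frac{|W^*|}{|K|}
\leq(3\beta\rho)^d\,\frac{|K^*|}{|W|}\leq(12\beta\rho^2)^d\,.\]
Hence $N\leq(48\beta\rho^3)^d\leq\rho^{5d}$. \bbx

\pf{Proof of Theorem~\ref{th-C}}
For $j=0,1,2,\ldots$ let $\Lambda_j$ be a maximal subset of
\[\{y\in\partial K\,;\,2^j\leq\tau(y)<2^{j+1}\}\]
whose points are at mutual distances at least $1/d$. By
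Lemma~\ref{lem-D}, $\#\Lambda_j\leq(2^{j+6}\beta)^{5d}$. By maximality,
every point of $\partial K$ is at distance less than $1/d$ from some
point of $\bigcup_j\Lambda_j$.

For $y\in\Lambda_j$ define
\[E_y=\frac{y}{2}+\left(1-\frac{2}{d}\right)M_{1/2}(y)
=\left(1-\frac{2}{d}\right)\left(\frac{y}{2}+M_{1/2}(y)\right)
+\frac{y}{d}\,.\]
As $y/2+M_{1/2}(y)\subset K$, we have $E_y\subset(1-1/d)K$. The set
$E_y$ is symmetric about $y/2$. So $a\in E_y$ implies
$\|y-a\|\leq 1-1/d$, and then $a+\inter K$ contains every point at
distance less than $1/d$ from $y$. Moreover, $(1-2/d)^d\geq 1/16$ for
$d\geq 4$, and (\ref{eq-G}) gives
\[|E_y|\geq 2^{j-d-4}|K|\,.\]

Let $b$ be a positive integer. We choose $N=16\,b\,d\,2^d$ independent
points $a_1,\ldots,a_N$, uniformly distributed in $K$. The probability
that one of the sets $E_y$, $y\in\bigcup_j\Lambda_j$, contains none of
them is at most
\[\sum_{j\geq 0}\#\Lambda_j\,\exp(-2^{j-d-4}N)
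\leq\sum_{j\geq 0}\left((2^{j+6}\beta)^5\exp(-b\,2^j)\right)^d\,.\]
We fix $b$, depending only on $\beta$, so that
$(2^{j+6}\beta)^5\exp(-b\,2^j)\leq 2^{-j-2}$ for all $j\geq 0$. The sum
is then less than $1$. So for some choice of the points, the sets
$a_i+\inter K$ cover $\partial K$. Together with $\inter K$ they cover
$K$, and $H(K)\leq N+1$. \bbx

\vskip 2mm\noindent
{\bf Problem. } Does the bound of Theorem~\ref{th-C} hold for all
convex bodies?

\section{Additive energy and the measure of symmetry}

The equality in (\ref{eq-D}) has a second application. Let
$g_K(x)=|K\cap(x+K)|$ be the covariogram of $K$. The normalized
{\em additive energy\/} of $K$ is the affine invariant
\[E(K)=\frac{1}{|K|^3}\int_{\rd{d}}g_K(x)^2\,dx\,.\]
It is the probability that $X+Y-Z\in K$, where $X,Y,Z$ are independent
and uniformly distributed in $K$. By the Riesz rearrangement inequality
it is maximal for ellipsoids, as is the volume product. We now find its
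minimum. The proof is a moment comparison of Berwald type for the
covariogram; see \cite{G-Z} for related uses of this method.

\begin{theo}\label{th-D}
Let $K$ be a convex body in $\rd{d}$. Then
\[E(K)\geq\binom{2d}{d}\binom{3d}{d}^{-1}\,,\]
with equality if and only if $K$ is a simplex.
\end{theo}

\pf{Proof}
By the Brunn-Minkowski inequality, $h=(g_K/|K|)^{1/d}$ is concave on
its support $K-K$. It is positive in the interior of $K-K$, and
$h\leq h(0)=1$. For $0<s<1$ let
\[D_s=\{x\,;\,h(x)\geq 1-s\}\,,\qquad V(s)=s^{-d}|D_s|\,.\]
Concavity gives $(s'/s)D_s\subset D_{s'}$ for $s'<s$. So $V$ is
non-increasing. Also $V(s)\to|K-K|$ as $s\to 1$.

Let $\mu$ be the probability measure on $]0,1[$ with density
$d\binom{2d}{d}s^d(1-s)^{d-1}$, and let $\psi(s)=2(1-s)^d$. A Beta
integral gives $\int\psi\,d\mu=\binom{2d}{d}\binom{3d}{d}^{-1}$. For
$k=1,2$ we have
\[\int h^{kd}=kd\int_0^1(1-s)^{kd-1}|D_s|\,ds\,.\]
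Since $\int h^d=|K|$ and $\int h^{2d}=E(K)|K|$, this reads
\begin{equation}\label{eq-H}
\int V\,d\mu=\binom{2d}{d}|K|\,,\qquad
\int V\psi\,d\mu=\binom{2d}{d}|K|\,E(K)\,.
\end{equation}
As $V$ is non-increasing and $\psi$ is strictly decreasing,
\[\iint\big(V(s)-V(s')\big)\big(\psi(s)-\psi(s')\big)
\,d\mu(s)\,d\mu(s')\geq 0\,,\]
with equality if and only if $V$ is constant. By (\ref{eq-H}), this is
the inequality $E(K)\geq\int\psi\,d\mu$.

Finally, $V$ is constant if and only if its mean $\binom{2d}{d}|K|$
equals its limit $|K-K|$ at $1$. By the case of equality in
(\ref{eq-C}), this happens exactly when $K$ is a simplex. \bbx

\begin{cor}\label{cor-A}
Every convex body $K$ in $\rd{d}$ contains a centrally symmetric convex
body $S$ with
\[\frac{|S|}{|K|}\geq\binom{2d}{d}\binom{3d}{d}^{-1}
\geq\left(\frac{16}{27}\right)^d\,.\]
\end{cor}

\pf{Proof}
Apply Lemma~\ref{lem-A} with $A=T=K$ and with the normalized Lebesgue
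measure on $K$. Then $F=g_K/|K|$ and $G(z)=|K\cap(z-K)|/|K|$. By
(\ref{eq-D}),
\[\max G\geq\frac{\int G^2}{\int G}=\frac{\int F^2}{|K|}=E(K)\,,\]
and Theorem~\ref{th-D} gives the first inequality. For the second one,
put $r_d=\binom{2d}{d}\binom{3d}{d}^{-1}$. Then $r_0=1$ and
\[\frac{r_{d+1}}{r_d}=\frac{16}{27}\cdot
\frac{d^2+d+1/4}{d^2+d+2/9}>\frac{16}{27}\,,\]
which completes the proof. \bbx
\medskip

\noindent{\bf Remark. } The bound $2^{-d}$ of Lemma~\ref{lem-B} was
improved in \cite{HSTV} and \cite{CHMT}. Together with \cite{K-L}, the
latter paper gives $(1/2+c)^d$ for large $d$, with a small absolute
constant $c>0$. Corollary~\ref{cor-A} has the base $16/27=0.592\ldots$,
and it does not use the slicing theorem. The conjectured best base is
$2/e=0.735\ldots$, which corresponds to the simplex (see \cite{F-R}).

\begin{thebibliography}{99}

\bibitem{A-S} S. Artstein-Avidan and B. A. Slomka, On weighted covering
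numbers and the Levi-Hadwiger conjecture, {\em Israel J. Math.}
{\bf 209} (2015), 125--155.

\bibitem{AFM} S. Arya, G. D. da Fonseca and D. M. Mount, Economical
convex coverings and applications, {\em SIAM J. Comput.} {\bf 53}
(2024).

\bibitem{B-K} K. Bezdek and M. A. Khan, The geometry of homothetic
covering and illumination, in {\em Discrete Geometry and Symmetry},
Springer, 2018, 1--30.

\bibitem{B-M} J. Bourgain and V. D. Milman, New volume ratio properties
for convex symmetric bodies in $\R^n$, {\em Invent. Math.} {\bf 88}
(1987), 319--340.

\bibitem{C-G} S. Campi and P. Gronchi, On volume product inequalities
for convex sets, {\em Proc. Amer. Math. Soc.} {\bf 134} (2006),
2393--2402.

\bibitem{CHMT} M. Campos, P. van Hintum, R. Morris and M. Tiba, Towards
Hadwiger's conjecture via Bourgain slicing, {\em Int. Math. Res. Not.}
(2024).

\bibitem{CLXX} S. Chen, Y. Li, D. Xi and Z.-F. Xu, The Mahler
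conjecture in three dimensions, arXiv:2605.09334 (2026).

\bibitem{D-G} L. Danzer and B. Gr\"unbaum, \"Uber zwei Probleme
bez\"uglich konvexer K\"orper von P. Erd\H{o}s und von V. L. Klee,
{\em Math. Z.} {\bf 79} (1962), 95--99.

\bibitem{F-R} I. F\'ary and L. R\'edei, Der zentralsymmetrische Kern
und die zentralsymmetrische H\"ulle von konvexen K\"orpern,
{\em Math. Ann.} {\bf 122} (1950), 205--220.

\bibitem{G-Z} R. J. Gardner and G. Zhang, Affine inequalities and
radial mean bodies, {\em Amer. J. Math.} {\bf 120} (1998), 505--528.

\bibitem{Had} H. Hadwiger, Ungel\"oste Probleme Nr.~20,
{\em Elem. Math.} {\bf 12} (1957), 121.

\bibitem{HSTV} H. Huang, B. A. Slomka, T. Tkocz and B.-H. Vritsiou,
Improved bounds for Hadwiger's covering problem via thin-shell
estimates, {\em J. Eur. Math. Soc.} {\bf 24} (2022), 1431--1448.

\bibitem{K-L} B. Klartag and J. Lehec, Affirmative resolution of
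Bourgain's slicing problem using Guan's bound,
{\em Geom. Funct. Anal.} {\bf 35} (2025).

\bibitem{Levi} F. W. Levi, \"Uberdeckung eines Eibereiches durch
Parallelverschiebung seines offenen Kerns, {\em Arch. Math.} {\bf 6}
(1955), 369--370.

\bibitem{Lov} L. Lov\'asz, On the ratio of optimal integral and
fractional covers, {\em Discrete Math.} {\bf 13} (1975), 383--390.

\bibitem{M-R} M. Meyer and S. Reisner, Shadow systems and volumes of
polar convex bodies, {\em Mathematika} {\bf 53} (2006), 129--148.

\bibitem{Nas} M. Nasz\'odi, Fractional illumination of convex bodies,
{\em Contrib. Discrete Math.} {\bf 4} (2009), 83--88.

\bibitem{OAI} OpenAI, The Mahler conjecture for general convex bodies,
preprint (2026), {\tt github.com/openai/math}.

\bibitem{Rog} C. A. Rogers, A note on coverings, {\em Mathematika}
{\bf 4} (1957), 1--6.

\bibitem{R-S} C. A. Rogers and G. C. Shephard, The difference body of a
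convex body, {\em Arch. Math.} {\bf 8} (1957), 220--233.

\bibitem{R-Z} C. A. Rogers and C. Zong, Covering convex bodies by
translates of convex bodies, {\em Mathematika} {\bf 44} (1997),
215--218.

\bibitem{Rud} M. Rudnev, An improved sum-product inequality in fields
of prime order, {\em Int. Math. Res. Not.} (2012), 3693--3705.

\bibitem{Sant} L. A. Santal\'o, Un invariante af\'{\i}n para los
cuerpos convexos del espacio de $n$ dimensiones, {\em Portugal. Math.}
{\bf 8} (1949), 155--161.

\bibitem{Sch} R. Schneider, {\em Convex Bodies: The Brunn-Minkowski
Theory}, second edition, Cambridge University Press, 2014.

\bibitem{Shen} C.-Y. Shen, An extension of Bourgain and Garaev's
sum-product estimates, {\em Acta Arith.} {\bf 135} (2008), 351--356.

\bibitem{Stein} S. Stein, The symmetry function in a convex body,
{\em Pacific J. Math.} {\bf 6} (1956), 145--148.

\end{thebibliography}
\end{document}
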